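\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newenvironment{proof}{\noindent{\bf Proof}~}{\hfill$\Box$\medskip}
\newenvironment{numitem}{\refstepcounter{equation}\begin{enumerate}%
\item[(\theequation)]}{\end{enumerate}}

\def\Zset{{\mathbb Z}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\def\sC{{\mathsf C}}
\def\sD{{\mathsf D}}
\def\slope{{\rm sl}}

\begin{document}

\title{On the size of strongly separated set-systems on one level
(a polynomial lower bound for levels of pseudo-line arrangements)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} \small
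A largest weakly separated, or chord separated, collection of $k$-element
subsets of $\{1,\ldots,n\}$ has $k(n-k)+1$ members. The corresponding number
$s(n,k)$ for strongly separated collections is unknown, and to find its order of
growth is the $k$-level (or $k$-set) problem for pseudo-lines. For $k\le n/2$,
the known bounds are $n\,e^{\Omega(\sqrt{\log k})}$ from below and $O(nk^{1/3})$
from above. We prove that $s(n,k)=\Omega(nk^{1/5})$. In particular, the middle
level of a rhombus tiling on the $n$-zonogon, or of an arrangement of $n$
pseudo-lines, can have $\Omega(n^{6/5})$ vertices. So the conjecture of Erd\H os,
Lov\'asz, Simmons and Straus, that there are at most $n^{1+o(1)}$ halving lines,
is false for pseudo-lines. The construction is explicit. It iterates a
substitution on words under which the distribution of letters in every factor
remains unimodal.

\medskip
{\em Keywords}\,: strongly separated sets, rhombus tiling, pseudo-line
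arrangement, $k$-level, halving lines, reduced word

\medskip
{\em AMS Subject Classification}\, 52C30, 05E10, 05B45
\end{quote}

\baselineskip=15pt
\parskip=2pt

\section{Introduction} \label{sec:intr}

We write $[n]$ for $\{1,2,\ldots,n\}$ and call the family $\binom{[n]}{k}$ of its
$k$-element subsets the $k$-th \emph{level} of $2^{[n]}$. For $X,Y\subseteq[n]$,
the notation $X<Y$ means that every element of $X$ is smaller than every element
of $Y$.
\medskip

\noindent\textbf{Definitions.} Sets $X,Y\subseteq[n]$ are \emph{strongly
separated} if $X-Y<Y-X$ or $Y-X<X-Y$ (Leclerc and Zelevinsky~\cite{LZ}). They are
\emph{chord separated} if no four elements $i<j<k<l$ belong alternately to $X-Y$
and $Y-X$ (Galashin~\cite{gal}). For sets of equal size, the only case we need,
the \emph{weak separation} of~\cite{LZ} is the same as chord separation. A family
of pairwise strongly (weakly, chord) separated sets is an \emph{s-collection}
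(resp. \emph{w-collection}, \emph{c-collection}).
\medskip

Danilov, Karzanov and Koshevoy~\cite{DKK} compared these three sorts of
collections inside one geometric object, a cubillage of the cyclic zonotope
$Z(n,3)$. Its vertices form a maximal c-collection, and the largest s- and
w-collections in it are carried by surfaces called membranes. In the whole of
$2^{[n]}$, the largest s- and w-collections have the same size
$\binom n2+n+1$. On a single level the two sorts behave quite differently. The
weak case is completely understood:

\begin{numitem} \label{eq:weak}
\cite{DKK2,OPS} every maximal w-collection in $\binom{[n]}{k}$ has $k(n-k)+1$
members.
\end{numitem}

\noindent By~\cite{gal}, these collections are the horizontal sections of
cubillages. We address the strong case: how large can an s-collection in
$\binom{[n]}{k}$ be? Let $s(n,k)$ denote the maximum size. Passing to complements,
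one may assume that $k\le n/2$.

In other terms, this is one of the oldest open problems of combinatorial geometry.
The $k$-element subsets that straight lines cut off from $n$ points in the plane
are called \emph{$k$-sets}. Lov\'asz~\cite{lov} and Erd\H os, Lov\'asz, Simmons
and Straus~\cite{ELSS} asked how many of them there can be. They obtained the
bounds $\Omega(n\log n)$ and $O(n^{3/2})$ for $k=n/2$, and it is conjectured
in~\cite{ELSS} that the truth is $n^{1+o(1)}$. In the dual form, one asks for the
number of vertices on the $k$-th level of an arrangement of $n$ lines. When lines
are replaced by pseudo-lines (or point sets by the allowable sequences of Goodman
and Pollack~\cite{GP}), the question becomes that of estimating $s(n,k)$; see
Sect.~\ref{sec:backgr}. To our knowledge, the best bounds so far are the
following.

\begin{numitem} \label{eq:upper}
$s(n,k)=O(nk^{1/3})$.
\end{numitem}
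\begin{numitem} \label{eq:lower}
$s(n,k)\ge n\,e^{\Omega(\sqrt{\log k})}$.
\end{numitem}

\noindent The bound~\eqref{eq:upper} was proved by Dey~\cite{dey} for lines and
extended to pseudo-lines by Tamaki and Tokuyama~\cite{TT}; see also~\cite{SS}. A
bound of the form~\eqref{eq:lower} for the middle level was found in 1982 by Klawe,
Paterson and Pippenger~\cite{KPP}. T\'oth~\cite{toth} attained it with straight
lines, and Nivasch~\cite{niv} improved the constant in the exponent.
Eppstein~\cite{epp} showed that the order $nk^{1/3}$ is attained in the more
general problem of parametric matroid optimization, but his examples are not
levels. So it has remained open whether $s(n,n/2)$ exceeds $n^{1+\epsilon}$ for
some $\epsilon>0$.

Our main result answers this in the affirmative.

\begin{theorem} \label{tm:main}
For all $1\le k\le n/2$,
$$
s(n,k)\ \ge\ \frac{n\,k^{1/5}}{20000}.
$$
In particular, $s(n,\lfloor n/2\rfloor)=\Omega(n^{6/5})$.
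\end{theorem}

\begin{corollary} \label{cor:main}
For all $1\le k\le n/2$, there exist:
\begin{itemize}
\item[\rm(i)] a rhombus tiling on the zonogon $Z(n,2)$ with $\Omega(nk^{1/5})$
vertices at height $k$;
\item[\rm(ii)] a simple arrangement of $n$ pseudo-lines with $\Omega(nk^{1/5})$
crossings that have exactly $k-1$ pseudo-lines below them;
\item[\rm(iii)] a reduced word for the longest permutation of $[n]$ in which the
transposition $(k,k+1)$ occurs $\Omega(nk^{1/5})$ times.
\end{itemize}
\end{corollary}

Thus the conjecture from~\cite{ELSS} fails for pseudo-lines. Any proof of an upper
bound $o(n^{6/5})$ for halving lines must use properties of straight lines that
pseudo-lines do not share. We do not claim that our arrangements can be drawn with
straight lines.

The proof has two parts.

(a) We split $[n]$ into consecutive intervals and consider sets that meet each
interval in an initial segment. A letter $i$ is an instruction to remove one
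element from the $i$-th interval and add one to the next interval. So a word
describes a sequence of sets of equal size. These sets are strongly separated if
the letters in every factor of the word have a unimodal distribution. The size of
the ground set is governed by the number of letters and by the steepness of these
distributions.

(b) We give a substitution that preserves a strict form of this unimodality. It
multiplies the length of the word by 64, the number of letters by about 2, and the
steepness by about 16. So the collection grows by the factor 64 while the ground
set grows by about 32, whence the exponent $6/5$.

Recursive replacement of lines by bundles of parallel ones is familiar from the
earlier lower bounds~\cite{toth,niv}. There the factor by which the number of
lines is multiplied has to grow with the depth of the recursion, which leads
to~\eqref{eq:lower}. In our construction it stays bounded. On the distributions of
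letters, the substitution acts by Chaikin's corner cutting rule~\cite{chai}, the
subdivision rule of quadratic splines, which is well known to preserve unimodality.
The work lies in ordering the new letters so that unimodality holds for all
factors, including those that begin and end in the middle of a substituted block.

Section~\ref{sec:backgr} explains the geometric meaning of $s(n,k)$.
Section~\ref{sec:words} introduces \emph{sharp} words and turns them into
s-collections. The blocks used in the substitution are constructed in
Section~\ref{sec:blocks}, and Section~\ref{sec:refine} proves that the
substitution preserves sharpness. The last Section~\ref{sec:proof} completes the
proof and states what remains open. The proof of Theorem~\ref{tm:main} uses no
outside results.


\section{Backgrounds} \label{sec:backgr}

\subsection{Rhombus tilings and their levels} \label{ssec:tilings}

Take vectors $\xi_i=(x_i,1)$ with $x_1<\cdots<x_n$. The zonogon $Z(n,2)$ is the sum
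of the segments $[0,\xi_i]$. A set $X\subseteq[n]$ is represented by the point
$\sum_{i\in X}\xi_i$, whose height is $|X|$. A \emph{rhombus tiling} $T$ subdivides
$Z(n,2)$ into parallelograms $\rho(X|ij)$ with the vertices $X$, $X\cup\{i\}$,
$X\cup\{j\}$, $X\cup\{i,j\}$, where $i,j\notin X$. Let $V_T\subseteq 2^{[n]}$ be its
vertex set.

\begin{theorem} {\rm\cite{LZ}} \label{tm:LZ}
The inclusion-wise maximal s-collections in $2^{[n]}$ are precisely the sets
$V_T$, where $T$ is a rhombus tiling on $Z(n,2)$.
\end{theorem}

So $s(n,k)$ is the largest number of vertices that a rhombus tiling can have at
height $k$. For $0<k<n$, these vertices cut the horizontal section of the zonogon
into the diagonals of the tiles $\rho(X|ij)$ with $|X|=k-1$. Therefore, the largest
number of such tiles is $s(n,k)-1$.

Every rhombus tiling occurs as an s-membrane in some cubillage of $Z(n,3)$
\cite[Sect.~5.1]{DKK}. So $s(n,k)-1$ is also the greatest length of a path along
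which an s-membrane can meet the $k$-th section of a cubillage.

\subsection{Pseudo-lines and reduced words} \label{ssec:pseudo}

A \emph{simple arrangement of pseudo-lines} is a finite family of graphs of
continuous functions on the real line, such that any two have exactly one common
point, where they cross, and no three have a common point. Such arrangements are
the planar duals of rhombus tilings. The tiles with a side parallel to $\xi_i$ form
the $i$-th pseudo-line, and $\rho(X|ij)$ becomes the crossing of the pseudo-lines
$i$ and $j$, with $X$ being the set of pseudo-lines below it. Reading the crossings
from left to right, one obtains a reduced word for the longest permutation, in
which this crossing gives the transposition $(|X|+1,|X|+2)$; see~\cite{eln}.
Consequently,

\begin{numitem} \label{eq:equiv}
$s(n,k)-1$ is the largest number of crossings with exactly $k-1$ pseudo-lines below
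them in a simple arrangement of $n$ pseudo-lines, and also the largest number of
occurrences of $(k,k+1)$ in a reduced word for the longest permutation of $[n]$.
\end{numitem}

\subsection{Reduction to the middle level} \label{ssec:middle}

Two inequalities will be used:
\begin{equation} \label{eq:monot}
s(n+2,k+1)\ge s(n,k)\qquad\mbox{and}\qquad
s(n,k)\ge\lfloor n/2k\rfloor\, s(2k,k).
\end{equation}
For the first one, add the element $n+1$ to all members of a collection. For the
second, take $\lfloor n/2k\rfloor$ disjoint intervals of size $2k$ in $[n]$ and put
a copy of the same collection into each. Members $X,Y$ of different copies satisfy
$X<Y$ or $Y<X$, so they are strongly separated.


\section{Sharp words} \label{sec:words}

By a \emph{word} we mean a finite sequence of integers, its \emph{letters}. A
\emph{factor} of a word is a subsequence of consecutive terms. For a word $f$ and
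$i\in\Zset$, let $f(i)$ be the number of occurrences of $i$ in $f$. The
\emph{slope} $\slope(w)$ of a word $w$ is the maximum of $|f(i)-f(i+1)|$ over all
factors $f$ of $w$ and all $i\in\Zset$.
\medskip

\noindent\textbf{Definition.} A word $w$ is \emph{sharp} if
\begin{itemize}
\item[(S1)] any two consecutive terms of $w$ differ by at most 1;
\item[(S2)] for every factor $f$ of $w$ and every letter $i$ occurring in $f$, at
least one of the inequalities $f(i)>f(i-1)$ and $f(i)>f(i+1)$ holds.
\end{itemize}

For example, the word $1\,2\,2\,3$ is sharp, while $1\,2\,3$ is not.

\begin{lemma} \label{lm:unimodal}
For every nonempty factor $f$ of a sharp word, there is $p\in\Zset$ such that
$f(i-1)\le f(i)$ for all $i\le p$, and $f(i-1)\ge f(i)$ for all $i>p$.
\end{lemma}
\begin{proof}
Let $p$ be the largest integer with $f(p-1)<f(p)$. Suppose that $f(i-1)>f(i)$ for
some $i<p$. Choose $m\in\{i,\ldots,p-1\}$ with $f(m)$ minimum. Then
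$f(m)\le f(m-1)$ and $f(m)\le f(m+1)$. The letters $i-1$ and $p$ occur in $f$, so
$m$ occurs as well, by~(S1). This contradicts~(S2).
\end{proof}

\begin{prop} \label{pr:word-coll}
Let $w$ be a sharp word of length $M$ whose letters lie in an interval of $K-1$
integers, and let $h\ge\slope(w)$ be a positive integer. Then $s(2Kh,Kh)\ge M+1$.
\end{prop}
\begin{proof}
Shifting the letters, assume that they lie in $[K-1]$. Split $[2Kh]$ into intervals
$I_1<\cdots<I_K$ of size $2h$. For $t=0,\ldots,M$, let $w_t$ be the prefix of $w$ of
length $t$. Let $X_t$ be the set that contains, from each $I_i$, exactly the first
$$
h+w_t(i-1)-w_t(i)
$$
elements. These numbers lie between $0$ and $2h$. Their sum is $Kh$, because
$w_t(0)=w_t(K)=0$. So $|X_t|=Kh$.

Let $t<t'$, and let $f$ be the factor for which $w_{t'}=w_tf$. Then
$$
|X_{t'}\cap I_i|-|X_t\cap I_i|=f(i-1)-f(i).
$$
This is nonzero when $i$ is the smallest letter of $f$, so $X_t\ne X_{t'}$. Take $p$
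as in Lemma~\ref{lm:unimodal}. Since both sets meet each $I_i$ in an initial
segment, $X_t-X_{t'}$ lies in the intervals $I_i$ with $i\le p$, and $X_{t'}-X_t$
lies in those with $i>p$. Thus $X_0,\ldots,X_M$ are distinct and pairwise strongly
separated.
\end{proof}


\section{Blocks} \label{sec:blocks}

In this section words are written in four symbols $\sA,\sB,\sC,\sD$, which will
later stand for four consecutive integers. The numbers of occurrences of these
symbols in a word $f$ are denoted by $a(f),b(f),c(f),d(f)$, or simply by $a,b,c,d$.
We write $f^\ast$ for the word $f$ read backwards. The \emph{mirror image}
$\overline f$ is obtained from $f$ by the exchanges $\sA\leftrightarrow\sD$ and
$\sB\leftrightarrow\sC$.

\subsection{The construction} \label{ssec:constr}

We start with five short words:
\begin{gather*}
E=\mathsf{ABABB},\qquad P=\mathsf{BBABB},\qquad Q=\mathsf{BBABABB},\\
R=\mathsf{BBABBB},\qquad S=\mathsf{BBBAABBB}.
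\end{gather*}
Note that $P,Q,S$ are palindromes. For each integer $t\ge1$, put
\begin{align*}
\beta_t^{\sA\sA}&=E\,\overline P\,P\,\overline Q\,R\;
 (\overline S\,S)^{4(t-1)}\;\overline S\,R^\ast\,\overline Q\,P\,\overline P\,E^\ast,\\
\beta_t^{\sA\sD}&=E\,\overline P\,P\,\overline P\,P\;(\overline S\,S)^{2(t-1)}\;
 \overline Q\,Q\;(\overline S\,S)^{2(t-1)}\;\overline P\,P\,\overline P\,P\,
 \overline E^{\,\ast}.
\end{align*}
Let $\beta_t^{\sD\sD}$ and $\beta_t^{\sD\sA}$ be the mirror images of
$\beta_t^{\sA\sA}$ and $\beta_t^{\sA\sD}$, respectively. These four words are the
\emph{blocks of weight} $t$. The superscript shows the first and the last symbol.
Consecutive symbols of a block are equal or adjacent in the order
$\sA,\sB,\sC,\sD$, and no symbol occurs four times in a row.

The word $\beta_t^{\sA\sA}$ is a palindrome, and
$(\beta_t^{\sA\sD})^\ast=\beta_t^{\sD\sA}$. So the set of blocks is closed under
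both reversal and taking mirror images.

The maximal factors of a block that consist of $\sA$'s and $\sB$'s are its
\emph{left segments}, and those consisting of $\sC$'s and $\sD$'s are its
\emph{right segments}. They are just the factors displayed in the formulas above.
The following tables refer to $t=1$. They give the numbers of symbols read from the
beginning of the block to the end of each segment.
$$
\begin{array}{c|rrrrrrrrrrr}
\beta_1^{\sA\sA}& E&\overline P&P&\overline Q&R&\overline S&R^\ast&\overline Q&P&
 \overline P&E^\ast\\ \hline
a& 2&2&3&3&4&4&5&5&6&6&8\\
b& 3&3&7&7&12&12&17&17&21&21&24\\
c& 0&4&4&9&9&15&15&20&20&24&24\\
d& 0&1&1&3&3&5&5&7&7&8&8\\ \hline
b-c& 3&-1&3&-2&3&-3&2&-3&1&-3&0
\end{array}
$$
$$
\begin{array}{c|rrrrrrrrrrrr}
\beta_1^{\sA\sD}& E&\overline P&P&\overline P&P&\overline Q&Q&\overline P&P&
 \overline P&P&\overline E^{\,\ast}\\ \hline
a& 2&2&3&3&4&4&6&6&7&7&8&8\\
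b& 3&3&7&7&11&11&16&16&20&20&24&24\\
c& 0&4&4&8&8&13&13&17&17&21&21&24\\
d& 0&1&1&2&2&4&4&5&5&6&6&8\\ \hline
b-c& 3&-1&3&-1&3&-2&3&-1&3&-1&3&0
\end{array}
$$
For $t>1$, the block contains $4(t-1)$ additional copies of $\overline S\,S$, each
with $(a,b,c,d)=(2,6,6,2)$. All of them are inserted after the third left segment
or later, at places where $b-c=3$. In particular,

\begin{numitem} \label{eq:total}
every block of weight $t$ has $(a,b,c,d)=8t\,(1,3,3,1)$.
\end{numitem}

\subsection{Factors and pieces of blocks} \label{ssec:pieces}

A left segment of a block is either $E$, standing at the very beginning, or
$E^\ast$, standing at the very end, or one of $P,Q,R,R^\ast,S$. By inspection,

\begin{numitem} \label{eq:segm}
the inequality $b>a$ holds for every nonempty prefix of $E^\ast,P,Q,R,R^\ast,S$, and
for every nonempty suffix of $E,P,Q,R,R^\ast,S$.
\end{numitem}

\begin{lemma} \label{lm:inside}
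If a factor of a block contains both $\sB$ and $\sC$, then it has $b>a$ and $c>d$.
\end{lemma}
\begin{proof}
Since the factor contains $\sC$, it meets each left segment in a prefix or a suffix
of that segment. It meets an initial $E$ in a suffix, and a final $E^\ast$ in a
prefix. Since the factor contains $\sB$, one of these intersections is nonempty. So
$b>a$ by~\eqref{eq:segm}. The mirror image gives $c>d$.
\end{proof}

By a \emph{piece} we mean a prefix or a suffix of a block, possibly empty. It is an
\emph{$\sA$-piece} or a \emph{$\sD$-piece} according to the symbol standing at the
corresponding end of the block. Read from that end, an $\sA$-piece is a prefix of
some $\beta_t^{\sA\sA}$ or $\beta_t^{\sA\sD}$. The $\sD$-pieces are the mirror
images of the $\sA$-pieces.

\begin{lemma} \label{lm:piece}
Every piece satisfies
$$
b-a\ge-1,\quad c-d\ge-1,\quad |b-c|\le3,\quad b-3a\ge-6,\quad c-3d\ge-6.
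$$
\end{lemma}
\begin{proof}
This system of inequalities is invariant under taking mirror images. So it suffices
to consider a prefix of $\beta_t^{\sA\sA}$ or $\beta_t^{\sA\sD}$.

If the prefix contains $\sC$, then it contains $\sB$, and the first two inequalities
follow from Lemma~\ref{lm:inside}. Otherwise it is a prefix of $E$, and they are
immediate.

The number $b-c$ is monotone along each segment. At the ends of segments it lies
between $-3$ and $3$, by the tables. Along an inserted copy of $\overline S\,S$ it
goes from $3$ to $-3$ and back. This gives the third inequality.

By the tables, $b-3a\ge-3$ and $c-3d\ge-3$ at the ends of all segments. A whole
segment $S$ or $\overline S$ changes neither of these numbers, so the same is true
for every $t$. Along the initial segment $E$, we have $b-3a\ge-5$ and $c-3d=0$.
Every prefix of $P,Q,R,R^\ast,S,E^\ast$ has $b-3a\ge-3$. Therefore, along any other
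segment, each of $b-3a$ and $c-3d$ falls by at most 3 below its value at the
beginning of the segment. The last two inequalities follow.
\end{proof}

The next property will be responsible for factors that cross the border between two
neighboring blocks.

\begin{lemma} \label{lm:junction}
Let $f$ and $g$ be $\sA$-pieces, possibly of different blocks, such that
$1\le a(g)\le c(f)-b(f)$. Then $b(f)-a(f)>b(g)-a(g)$.
\end{lemma}
\begin{proof}
We regard both pieces as prefixes. Put $\gamma:=c(f)-b(f)$. Then
$\gamma\in\{1,2,3\}$, by Lemma~\ref{lm:piece}.

Each of $\beta_t^{\sA\sA}$ and $\beta_t^{\sA\sD}$ begins with $E\,\overline P\,P$,
followed by a right segment and then by $\mathsf{BBA}$. So the largest values of
$b-a$ on its prefixes with $a\le1$, $a\le2$ and $a\le3$ are $0$, $3$ and $6$,
respectively. (They are attained just before the second, third and fourth $\sA$.)
Hence $b(g)-a(g)\le3\gamma-3$.

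On the other hand, the tables show that $c-b$ can reach the value $\gamma$ only
after the $\gamma$-th left segment has been completed. At the ends of the first,
second and third left segments, $b-a$ is at least $1$, $4$ and $7$, respectively.
By~\eqref{eq:segm}, it never falls below its value at the end of an earlier left
segment. Hence $b(f)-a(f)\ge3\gamma-2$.
\end{proof}


\section{Refinement of a sharp word} \label{sec:refine}

\subsection{The substitution} \label{ssec:subst}

Let $w$ be a nonempty sharp word. Split it into \emph{runs}, the maximal factors
consisting of equal letters. A run of the letter $k$ is called a $k$-\emph{run}. The
letters of neighboring runs differ by exactly 1.
\medskip

\noindent\textbf{Definition.} A \emph{refinement} $w'$ of $w$ is obtained by
replacing each $k$-run of length $t$ by a block of weight $t$, in which
$$
\sA=2k-1,\qquad \sB=2k,\qquad \sC=2k+1,\qquad \sD=2k+2.
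$$
An end of this block is $\sA$ if the neighboring run on that side is a $(k-1)$-run,
and $\sD$ if it is a $(k+1)$-run. The first symbol of the first block and the last
symbol of the last block are chosen from $\sA,\sD$ arbitrarily. The block replacing
a $k$-run is called a $k$-\emph{block}.
\medskip

Where a $k$-block meets a $(k+1)$-block, the former has the letter $2k+2$ and the
latter has the letter $2k+1$. Therefore,

\begin{numitem} \label{eq:S1}
$w'$ satisfies (S1), and all runs of $w'$ have length at most 3.
\end{numitem}

Let $y$ be a factor of $w$ formed by whole runs, and let $y'$ be the corresponding
factor of $w'$. By~\eqref{eq:total},
$$
y'(2k)=8\bigl(3y(k)+y(k-1)\bigr),\qquad y'(2k+1)=8\bigl(3y(k)+y(k+1)\bigr).
$$
Up to scaling, this is Chaikin's rule. It implies that
\begin{equation} \label{eq:slopes}
\begin{aligned}
y'(2k)-y'(2k-1)&=16\bigl(y(k)-y(k-1)\bigr),\\
y'(2k)-y'(2k+1)&=8\bigl(y(k-1)-y(k+1)\bigr).
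\end{aligned}
\end{equation}

An arbitrary factor $g$ of $w'$ either lies within one block or has the form
\begin{equation} \label{eq:decomp}
g=f_1\,y'\,f_2.
\end{equation}
Here $f_1$ is a nonempty suffix of the block of some run $x_1$, and $f_2$ is a
nonempty prefix of the block of a later run $x_2$. The factor $y$, possibly empty,
consists of the runs between $x_1$ and $x_2$.

\begin{lemma} \label{lm:slope}
If all runs of $w$ have length at most 3, then $\slope(w')\le16\,\slope(w)+144$.
\end{lemma}
\begin{proof}
By~\eqref{eq:total}, a letter occurs at most 72 times in a block of weight at most
3. So a factor of one block contributes at most 72, in absolute value, to a
difference $g(i)-g(i+1)$. By~\eqref{eq:slopes}, the part $y'$
in~\eqref{eq:decomp} contributes at most $16\,\slope(w)$.
\end{proof}

\subsection{Sharpness is preserved} \label{ssec:sharp}

The following is the key assertion of the paper.

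\begin{prop} \label{pr:sharp}
Every refinement $w'$ of a sharp word $w$ is sharp.
\end{prop}
\begin{proof}
In view of~\eqref{eq:S1}, we have to verify~(S2). Replace each letter $k$ of $w$ by
$-k$, and each letter $i$ of $w'$ by $1-i$. This turns $w$ into a sharp word and each
block into its mirror image, so the new $w'$ is a refinement of the new $w$. It also
exchanges the even and odd letters of $w'$. Hence it suffices to verify~(S2) for an
even letter $2k$.

Fix $k$. For a factor $g$ of $w'$, define
$$
u(g):=g(2k)-g(2k-1),\qquad v(g):=g(2k)-g(2k+1).
$$
Both functions are additive under concatenation. If $f$ is a factor of one block and
has $a,b,c,d$ symbols $\sA,\sB,\sC,\sD$, then
\begin{equation} \label{eq:contrib}
\bigl(u(f),v(f)\bigr)=
\begin{cases}
(b-a,\ b-c) & \mbox{for a $k$-block},\\
(d-c,\ d) & \mbox{for a $(k-1)$-block},\\
(0,\ -a) & \mbox{for a $(k+1)$-block},\\
(0,\ 0) & \mbox{for any other block}.
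\end{cases}
\end{equation}
Let $g$ contain the letter $2k$. We must show that $u(g)>0$ or $v(g)>0$.

Suppose first that $g$ lies within one block, which is then a $k$-block or a
$(k-1)$-block. If $2k+1$ does not occur in $g$, then $v(g)>0$. If it does, then $g$
lies in a $k$-block and contains both $\sB$ and $\sC$. So $u(g)>0$, by
Lemma~\ref{lm:inside}.

Now let $g=f_1y'f_2$, with $x_1,y,x_2$ as in~\eqref{eq:decomp}. We distinguish two
cases.
\medskip

\emph{Case 1}: the letter $k$ occurs in $y$. Form a factor $z$ of $w$ by adding to
$y$ those of $x_1,x_2$ that are not $k$-runs. Put
$$
p:=z(k)-z(k-1),\qquad q:=z(k)-z(k+1).
$$
Since $w$ is sharp and $k$ occurs in $z$, we have $p\ge1$ or $q\ge1$.
By~\eqref{eq:slopes},
$$
u(z')=16p,\qquad u(z')+2v(z')=16q.
$$
The word $g$ is obtained from $z'$ by making one change at each end. Let
$(\delta u,\delta v)$ be the effect of one such change on $(u,v)$, and let $a,b,c,d$
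refer to the piece that is added or removed. By~\eqref{eq:contrib}, the
possibilities are these:
\begin{itemize}
\item a piece of a $k$-block is added, and $(\delta u,\delta v)=(b-a,\ b-c)$;
\item a piece of a $(k-1)$-block is removed, and $(\delta u,\delta v)=(c-d,\ -d)$;
\item a piece of a $(k+1)$-block is removed, and $(\delta u,\delta v)=(0,\ a)$;
\item a piece of another block is removed, and $(\delta u,\delta v)=(0,\ 0)$.
\end{itemize}
In each of them, Lemma~\ref{lm:piece} gives
$$
\delta u\ge-1\qquad\mbox{and}\qquad\delta u+2\delta v\ge-7.
$$
(For the first one, $\delta u+2\delta v=(b-a)+2(b-c)\ge-1-6$. For the second,
$\delta u+2\delta v=c-3d\ge-6$.) If $p\ge1$, then $u(g)\ge16-2>0$. If $q\ge1$, then
$u(g)+2v(g)\ge16-14>0$, so one of $u(g),v(g)$ is positive.
\medskip

\emph{Case 2}: the letter $k$ does not occur in $y$. Then only $x_1$ and $x_2$ can be
$k$-runs in $x_1yx_2$. The remaining runs of this factor are consecutive, and there
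is at least one of them. By~(S1), their letters are either all greater or all smaller
than $k$.
\smallskip

\emph{Subcase 2a}: they are greater than $k$. Then the letters $2k-1$ and $2k$ can
occur in $g$ only within those of $f_1,f_2$ that are pieces of $k$-blocks. Such a
piece adjoins a $(k+1)$-block, so it is a $\sD$-piece. If it contains $\sB$, then it
contains $\sC$, and $b>a$ by Lemma~\ref{lm:inside}. If it does not contain $\sB$,
then $a=b=0$. As $2k$ occurs in $g$, at least one of these pieces contains $\sB$.
Hence $u(g)>0$.
\smallskip

\emph{Subcase 2b}: they are smaller than $k$. If neither $x_1$ nor $x_2$ is a
$k$-run, then $2k+1$ does not occur in $g$, and $v(g)>0$. So assume that at least one
of them is a $k$-run.

Let $y$ be nonempty. Then it contains a $(k-1)$-run. By~\eqref{eq:total}
and~\eqref{eq:contrib}, the block of this run contributes at least 8 to $v(g)$. Each
of the at most two pieces of $k$-blocks contributes at least $-3$, by
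Lemma~\ref{lm:piece}. All other contributions are nonnegative. Hence $v(g)\ge2$.

Finally, let $y$ be empty. Then one of $f_1,f_2$ is an $\sA$-piece $f$ of a
$k$-block, and the other is a nonempty $\sD$-piece of a $(k-1)$-block. Let $e$ be the
mirror image of the latter. It is an $\sA$-piece with $a(e)\ge1$.
By~\eqref{eq:contrib},
$$
u(g)=\bigl(b(f)-a(f)\bigr)-\bigl(b(e)-a(e)\bigr),\qquad
v(g)=b(f)-c(f)+a(e).
$$
If $v(g)\le0$, then $1\le a(e)\le c(f)-b(f)$. Applying Lemma~\ref{lm:junction} to $f$
and $e$, we obtain $u(g)>0$.
\end{proof}


\section{Proof of the main theorem} \label{sec:proof}

Let $w^{(0)}$ be the one-letter word $0$, and let $w^{(j+1)}$ be a refinement of
$w^{(j)}$ for $j\ge0$. By Proposition~\ref{pr:sharp}, all these words are sharp. They
have the following parameters.

\begin{itemize}
\item The length of $w^{(j)}$ is $64^j$, by~\eqref{eq:total}.
\item The letters of $w^{(j)}$ lie between $1-2^j$ and $2^{j+1}-2$. Indeed, a letter
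$k$ produces only letters between $2k-1$ and $2k+2$.
\item $\slope(w^{(j)})\le11\cdot16^j$. Indeed, $\slope(w^{(0)})=1$, and
$\slope(w^{(j+1)})+10\le16\,(\slope(w^{(j)})+10)$ by~\eqref{eq:S1} and
Lemma~\ref{lm:slope}.
\end{itemize}

Proposition~\ref{pr:word-coll} with $K=3\cdot2^j$ and $h=11\cdot16^j$ now gives
\begin{equation} \label{eq:final}
s(66\cdot32^j,\ 33\cdot32^j)>64^j\qquad\mbox{for all $j\ge0$}.
\end{equation}

Let $k\ge33$, and choose $j$ with $33\cdot32^j\le k<33\cdot32^{j+1}$.
By~\eqref{eq:final} and the first inequality in~\eqref{eq:monot},
$$
s(2k,k)>(32^j)^{6/5}>(k/1056)^{6/5}.
$$
The inequality $s(2k,k)>(k/1056)^{6/5}$ is trivial for $k<33$. For $n\ge2k$ we have
$\lfloor n/2k\rfloor\ge n/4k$. So the second inequality in~\eqref{eq:monot} yields
$$
s(n,k)\ \ge\ \frac{n}{4k}\Bigl(\frac{k}{1056}\Bigr)^{6/5}\ \ge\
\frac{n\,k^{1/5}}{20000}.
$$
This proves Theorem~\ref{tm:main}. Corollary~\ref{cor:main} follows from it by
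Theorem~\ref{tm:LZ} and~\eqref{eq:equiv}, since $s(n,k)\ge2$. \hfill$\Box$
\medskip

\noindent\textbf{Remark 1.} Together with~\eqref{eq:upper}, the theorem places
$s(n,\lfloor n/2\rfloor)$ between $n^{6/5}$ and $n^{4/3}$, up to constant factors. We
have not determined the true exponent. If blocks with the factor 8
in~\eqref{eq:total} replaced by $\mu$ still preserved sharpness, the same computation
would give the exponent $\log(8\mu)/\log(4\mu)$. The value $\mu=2$ would match the
upper bound. We do not know whether this or any other scheme attains $4/3$.
\medskip

\noindent\textbf{Remark 2.} The original problem for straight lines remains open.
Suppose one tries to realize the sets $X_t$ of Proposition~\ref{pr:word-coll} by
points among $K$ families of parallel lines. Then the slope of the segment joining
any two of the points has to agree with the position of the peak in the distribution
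of letters of the corresponding factor. For pseudo-lines it is enough that each
factor has just one peak, and this is the freedom that our construction uses.


\end{document}
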